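\documentclass[a4paper,abstracton]{scrartcl}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}

\title{Distinguishing numbers of finite vertex-transitive graphs of arbitrary valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The motion of a graph is the least number of vertices moved by a non-identity automorphism. We prove that a finite connected graph with maximum degree $\Delta$ and motion $m$ has distinguishing number $O(\Delta^{2/m})$, and has distinguishing number $2$ once $m$ exceeds a constant multiple of $\log\Delta$. Both bounds are optimal up to the constants, even for vertex-transitive graphs. This answers a question of Babai for finite graphs and addresses a problem of Lehner and Verret. We also show that no connected vertex-transitive graph of valency $\Delta\geq5$ has distinguishing number $\Delta$, and we determine which values above $O(\sqrt\Delta)$ occur.
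\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple, and $\log$ is the natural logarithm. A vertex colouring of a graph $G$ is \emph{distinguishing} if the identity is the only automorphism that preserves it. The \emph{distinguishing number} $D(G)$ is the smallest number of colours in such a colouring~\cite{AC}. Following Lehner and Verret~\cite{LV}, we call a vertex-transitive graph \emph{exceptional} if $D(G)\neq2$.

Among vertex-primitive graphs that are neither complete nor edgeless, only finitely many are exceptional~\cite{CNS,Seress}. H\"uning et al.~\cite{Huning} showed that exactly four connected graphs of valency $3$ are exceptional, and Lehner and Verret settled valency $4$.

\begin{theorem}[{\cite[Theorem 1.2]{LV}}]\label{thm:LV}
A connected $4$-valent vertex-transitive graph is exceptional if and only if it is $K_5$, $K_3\square K_3$, $K_4\square K_2$, $K_5\times K_2$ or a wreath graph $C_n[2K_1]$. None of these has distinguishing number $4$.
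\end{theorem}

They asked for a natural family that accounts for the exceptional graphs of every valency, up to finitely many for each~\cite[Problem 1.5]{LV}. A wreath graph has an automorphism that moves only two vertices. In general, the \emph{motion} of a graph with non-trivial automorphism group is the least number of vertices moved by a non-identity automorphism. Our main result shows that small motion is the source of exceptional graphs in every valency. It needs no transitivity assumption.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every connected graph $G$ with maximum degree $\Delta\geq2$ and motion $m$.
\begin{enumerate}[label=(\arabic*)]
\item $D(G)\leq C\Delta^{2/m}$.
\item If $m\geq C\log\Delta$, then $D(G)=2$.
\item If $m\geq C$ and $D(G)>2$, then for some $t$ there are $t$ disjoint sets of vertices of a common size $\sigma\leq(\log t)^2$, any two of which are interchanged by an involution in $\Aut G$ that fixes all other vertices.
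\end{enumerate}
\end{theorem}

Thus \emph{every} connected exceptional graph of valency $\Delta$ has motion less than $C\log\Delta$. Part (3) gives a description that does not involve the valency: either the motion is bounded by an absolute constant, or the graph contains many small interchangeable sets. Conversely, by the pigeonhole principle, such sets force $D(G)>2$ whenever $\sigma<\log_2t$. Parts (1) and (2) are best possible up to the value of $C$, even if finitely many graphs of each valency are excluded.

\begin{example}\label{ex:sharp}
For $n\geq5$ and $t\geq j\geq2$, let $G=C_n[tK_1]\square K_j$, a variant of \cite[Example 1.4]{LV}. It is vertex-transitive of valency $\Delta\leq3t$. The two factors are prime and non-isomorphic, so $\Aut G$ is the direct product of their automorphism groups, and $m=2j$. The $t$ copies of $K_j$ over one copy of $tK_1$ must be coloured differently, so $D(G)\geq t^{1/j}\geq(\Delta/3)^{2/m}$. For $t=2^j+1$ we obtain infinitely many exceptional graphs of the same valency with motion $2\log_2\Delta-O(1)$.
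\end{example}

The link between motion and distinguishing colourings goes back to \cite{CNS} and to Russell and Sundaram~\cite{RS}, whose bound requires the motion to be large compared with $\log|\Aut G|$. Babai asked whether, for connected countable graphs, it is enough for the motion to be large compared with $\Delta$, allowing finitely many exceptions for each $\Delta$; see~\cite{IKPW}. This was known for $\Delta=3$~\cite{Huning} and for claw-free graphs with $\Delta=4$~\cite{IKPW}. Part (2) answers the question for all finite graphs. For locally finite graphs of \emph{infinite} motion, Lehner, Pil\'sniak and Stawiski~\cite{LPS} obtained the bound $O(\sqrt\Delta\log\Delta)$, and Babai~\cite{Babai} then proved that two colours suffice. Part (1) gives $O(\sqrt\Delta)$ for finite graphs as soon as $m\geq4$.

Lehner and Verret also asked whether $D(G)=\Delta$ can occur in valency $\Delta\geq5$~\cite[Question 1.3]{LV}, and which gaps there are among the possible values. We answer the first question completely, and the second for all values above $O(\sqrt\Delta)$.

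\begin{theorem}\label{thm:gaps}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item No connected vertex-transitive graph of valency $\Delta\geq5$ has distinguishing number~$\Delta$.
\item There is an absolute constant $C'$ with the following property. For $\Delta\geq2$ and $d>C'\sqrt\Delta$, some connected vertex-transitive graph of valency $\Delta$ has distinguishing number $d$ if and only if $d-1$ divides $\Delta$, or $(\Delta+1)/(d-1)$ is an integer greater than $2$.
\end{enumerate}
\end{theorem}

Our constants are very large, so we do not obtain explicit lists like the one in Theorem~\ref{thm:LV}. We also leave open whether the threshold in Example~\ref{ex:sharp} is the true one.

\begin{question}
Does Theorem~\ref{thm:main}(2) hold with $2\log_2\Delta+O(1)$ in place of $C\log\Delta$?
\end{question}

\section{Definitions and auxiliary results}

We write $V=V(G)$ and $A=\Aut G$, and $N(v)$ for the neighbourhood of $v$. If a group $H$ acts on $V$ and $X\subseteq V$, then $H_X$ and $H_{(X)}$ are the setwise and pointwise stabilisers of $X$, and $H^X$ is the group induced on $X$ by $H_X$. A \emph{base} is a set with trivial pointwise stabiliser. Two vertices are \emph{twins} if their transposition is an automorphism.

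We use the following standard facts about finite groups; see \cite{Asch,Hup}.
\begin{enumerate}[label=(G\arabic*)]
\item If $S$ is subnormal and $J$ is normal in $H$, then $[J,S,\dots,S]\leq J\cap S$ when $S$ is repeated often enough.
\item A non-abelian simple subnormal subgroup is contained in, or centralised by, any given normal subgroup.
\item The Fitting subgroup is the intersection of the centralisers of the chief factors.
\item A nilpotent normal subgroup of a primitive group is trivial or regular.
\end{enumerate}
We need two consequences of the classification of finite simple groups. Every simple group $T$ is generated by two elements, so $|\Aut T|\leq|T|^2$. A primitive group of degree $t$ that does not contain $\Alt(t)$ has order less than $50t^{\sqrt t}$~\cite[Corollary 1.1]{Maroti}.

\begin{lemma}[\cite{CT,KWZ}]\label{lem:degree}
If $G$ is connected with maximum degree $\Delta\geq1$, then $D(G)\leq\Delta+1$. Equality holds only for $K_{\Delta+1}$, $K_{\Delta,\Delta}$ and $C_5$.
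\end{lemma}

The next lemma is a form of the Lov\'asz Local Lemma.

\begin{lemma}\label{lem:LLL}
Consider finitely many independent random variables, the $i$th of which is assigned a number $\eta_i\in(0,1]$, and finitely many events, each event $E$ being determined by a non-empty set $I_E$ of the variables. Put $x_E=\Pr(E)\exp(\sum_{i\in I_E}\eta_i)$. If $\sum_{E:\,i\in I_E}x_E\leq\eta_i/2$ for every $i$, then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Since $1-x\geq e^{-2x}$ on $[0,1/2]$, the product of $1-x_{E'}$ over the events $E'$ sharing a variable with $E$ is at least $\exp(-\sum_{i\in I_E}\eta_i)$. Now apply \cite[Lemma 5.1.1]{AS}.
\end{proof}

\begin{lemma}\label{lem:thin}
There is an absolute constant $c$ with the following property. Let $P$ be a permutation group of degree $t\geq2$ with a transitive normal subgroup $M\neq\Alt(t)$ that is a direct product of isomorphic simple groups. Write $s(g)$ for the number of points moved by $g$. Then
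\[
\log|P|\leq ct^{2/3},\qquad \min_{g\neq1}s(g)\geq t^{1/3}/c,\qquad \sum_{g\neq1}\exp\bigl(-ct^{-1/4}s(g)\bigr)\leq1 .
\]
\end{lemma}

\begin{proof}
We first show that $\log|P|=O(\sqrt t\log^2t)$. The centraliser of $M$ is semiregular, so $|P|\leq t|\Aut M|$. If $M$ is abelian, then $|M|=t$ and $|\Aut M|\leq t^{\log_2t}$. So let $M=T^r$ with $T$ non-abelian. Choose a minimal set of simple factors whose product is transitive. Each of them in turn at least doubles the orbit length, and the product of the other factors is semiregular. Hence $r\leq2\log_2t$. As $|\Aut M|\leq|T|^{2r}r!$, it remains to show that $\log|T|=O(\sqrt t\log t)$.

If $r\geq2$ and some factor is transitive, then another is semiregular, and $|T|\leq t$. If no factor is transitive, then $T$ has faithful actions on an orbit of the first factor and on the set of these orbits, and one of these two sets has size at most $\sqrt t$. If $r=1$, then $T$ acts faithfully and primitively on $t'\leq t$ blocks. Either $|T|<50t^{\sqrt t}$, or $T=\Alt(t')$ with $t'<t$. In the latter case a point stabiliser is a proper subgroup of $\Alt(t'-1)$, so $t'\leq5$ or $t\geq t'(t'-1)$. This proves the bound on $|P|$.

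It follows that $P$ has a base of size $b\leq\log_2|P|=O(\sqrt t\log^2t)$. Let $g\neq1$ move $s$ points. A random translate of the base contains $sb/t$ of them on average, and always at least one, so $s\geq t/b$. With probability at least $1/2$ it contains at most $2sb/t$ of them. An element is determined by its restriction to a base, so a fixed translate has this property for at most $t^{4sb/t}$ elements. Thus at most $2t^{4sb/t}\leq t^{6sb/t-1}$ elements move exactly $s$ points. Summing over the at most $t$ values of $s$ gives the last inequality.
\end{proof}

The proof of the last lemma in this section adapts the usual argument with tight sets for Hall's theorem.

\begin{lemma}\label{lem:hall}
Let $H$ be a permutation group on $V$, let $\mathcal B$ be a partition of $V$ into $H$-invariant sets, and let $\mathcal R\subseteq\mathcal B$. For $\mathcal S\subseteq\mathcal B$, let $H[\mathcal S]$ be the pointwise stabiliser of $V\setminus\bigcup\mathcal S$, and assume that $|H[\mathcal S]|\leq2^{|\mathcal S\cap\mathcal R|}$ for all $\mathcal S$. For each $B\in\mathcal R$, let a non-empty family of colourings of $B$ be given such that only the identity permutation of $B$ preserves all of them. Then we can choose one colouring from each family so that only the identity of $H$ preserves all chosen colourings.
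\end{lemma}

\begin{proof}
Let $f(\mathcal S)$ be the number of prime factors of $|H[\mathcal S]|$, counted with multiplicity. We use induction on $|\mathcal R|$, assuming only that $f(\mathcal S)\leq|\mathcal S\cap\mathcal R|$ for all $\mathcal S$. If $\mathcal R$ is empty, then $H=1$.

Call $\mathcal S$ \emph{tight} if equality holds. The subgroups $H[\mathcal S]$ are normal in $H$, so
\[
f(\mathcal S\cup\mathcal S')+f(\mathcal S\cap\mathcal S')\geq f(\mathcal S)+f(\mathcal S').
\]
Hence intersections of tight sets are tight. Let $B\in\mathcal R$. If no tight set contains $B$, colour $B$ by any member of its family. Otherwise let $\mathcal S_0$ be the smallest tight set containing $B$. Then $H[\mathcal S_0]$ acts non-trivially on $B$, or else $\mathcal S_0\setminus\{B\}$ would violate the assumption. Choose a colouring of $B$ that $H[\mathcal S_0]$ does not preserve. Replacing $H$ by the stabiliser of the chosen colouring lowers $f$ on every tight set containing $B$. So the assumption holds for $\mathcal R\setminus\{B\}$, and induction applies.
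\end{proof}

\section{The proof of Theorem~\ref{thm:main}}

Let $G$ be as in the theorem. We will partition $V$ into blocks of bounded size, called atoms, and colour them at random. There are two kinds of automorphisms to break.
\begin{enumerate}
\item Those that move an atom are treated in Section~\ref{sec:top}, which also proves part (1).
\item Those that fix every atom setwise are treated in Section~\ref{sec:bottom}, which proves parts (2) and (3).
\end{enumerate}
Section~\ref{sec:forest} describes the large alternating composition factors of $A$. Throughout, $\tau$ is a sufficiently large absolute constant. Implicit constants do not depend on $\tau$.

\subsection{A forest of orbits}\label{sec:forest}

Fix a chief series $1=M_0<M_1<\dots$ of $A$. A \emph{node} is an orbit of some $M_i$ on $V$. If a node $X$ is not a singleton, its \emph{level} is the least $i$ for which it is an $M_i$-orbit. Its \emph{children} are the $M_{i-1}$-orbits inside it, and its \emph{degree} is their number. The nodes form an $A$-invariant forest, whose roots are the orbits of $A$ and whose leaves are the singletons. Let $P_X$ be the group induced by $A_X$ on the children of $X$.

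A node of level $i$ and degree $t$ is \emph{alternating} if $t>\tau$ and $M_i$ induces $\Alt(t)$ on its children. Other non-singleton nodes are \emph{thin}. Lemma~\ref{lem:thin} applies to $P_X$ whenever $X$ is thin of degree greater than $\tau$.

If $X$ is alternating, then exactly one simple factor $T\cong\Alt(t)$ of $M_i/M_{i-1}$ acts non-trivially on its children. We call $T$ the \emph{owner} of $X$. The $t$ subgroups of index $t$ in $T$ are the \emph{labels} of $T$, and each child of $X$ is labelled by its stabiliser in $T$. Every label occurs once among the children of each node owned by $T$. The group $A$ acts on labels by conjugation, compatibly with its action on nodes. The \emph{shadow} of a label is the union of all nodes with that label. Distinct labels of the same level have disjoint shadows, so an automorphism that moves a label moves every node in its shadow. All shadows of $T$ have the same size, the \emph{width} of $T$.

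Call an owner $T$ \emph{free} if every even permutation of its shadows is induced by an automorphism fixing all vertices outside them.

\begin{lemma}\label{lem:tied}
To every owner $T$ that is not free we can assign a thin node $X_T$ of degree greater than $\tau$ so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item An automorphism that fixes all children of $X_T$ centralises $T$.
\item For each node $X$, the product of $|T|$ over all $T$ with $X_T=X$ is at most $|P_X|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T\cong\Alt(t)$ be a factor of $M_i/M_{i-1}$. Let $S\leq M_i$ be minimal among the subnormal subgroups of $A$ with image $T$. Every proper normal subgroup of $S$ lies in $M_{i-1}$. So $S$ is perfect, and $S\cap M_{i-1}$ is its only maximal normal subgroup. As $T$ is not free, $S$ moves a vertex $z$ outside the shadows of $T$. Let $X=X_T$ be the smallest $S$-invariant node containing $z$. The group induced by $S$ on the children of $X$ is non-trivial, so it has $T$ as a quotient. Hence $X$ has degree $t'\geq t$. Its level $j$ is at most $i$, because $S\leq M_i$ moves a child.

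Suppose that $X$ is alternating. Then $S$ induces a non-trivial perfect subnormal subgroup of $P_X$, which must be $\Alt(t')$, and the kernel is $S\cap M_{i-1}$. By (G1), $S\cap M_j$ also induces $\Alt(t')$, so $j=i$. But then $T$ owns $X$, contrary to the choice of $z$. Thus $X$ is thin.

Put $H=A_X$, and let $J$ be the kernel of $H$ on the children of $X$. If the image of $J$ modulo $M_{i-1}$ contained $T$, then by (G1) so would the image of $J\cap S$. This would give $S\leq J$, which is false. So $J$ centralises $T$ by (G2), proving (i).

For (ii), let $R_i$ be the product of the factors $T$ of $M_i/M_{i-1}$ with $X_T=X$. The image of $M_i\cap H$ in $M_i/M_{i-1}$ contains $R_i$. The image of $(M_{i-1}\cap H)(M_i\cap J)$ centralises $R_i$, and so meets it trivially. Therefore
\[
|(M_i\cap H)J:(M_{i-1}\cap H)J|=|M_i\cap H:(M_{i-1}\cap H)(M_i\cap J)|\geq|R_i|.
\]
Multiplying over all $i$ gives $|P_X|=|H:J|\geq\prod_i|R_i|$.
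\end{proof}

Call a free owner $T\cong\Alt(t)$ \emph{narrow} if its width is at most $(\log t)^2$. The next proof starts from the classical way of obtaining a $3$-cycle as a commutator.

\begin{lemma}\label{lem:narrow}
Let $T\cong\Alt(t)$ be narrow of width $\sigma$. Then any two shadows of $T$ are interchanged by an involution in $A$ that fixes all other vertices. Moreover, $m\leq2\sigma$ and $t\leq\Delta+1$.
\end{lemma}

\begin{proof}
As $t>\tau$, we have $t\geq10\sigma$. Choose an odd prime $q$ with $\sigma<q\leq3\sigma$. Any $q$ shadows are permuted cyclically by an automorphism of $q$-power order that fixes the other shadows setwise and the remaining vertices pointwise. Since $q>\sigma$, it fixes the other shadows pointwise. Take two such automorphisms whose supports share exactly one shadow. Their commutator permutes three shadows cyclically and fixes all other vertices. Call an automorphism with this property a \emph{rotation}. By conjugation, there are rotations of any three shadows in either direction.

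Suppose that $u\in A$ is supported on at most four shadows and maps a shadow $Y$ to a shadow $Y'$. For any third shadow $Y''$, some automorphism agrees with $u$ on $Y$ and fixes $Y''$ pointwise. To find it, conjugate $u$ by a rotation of $Y''$ and two further shadows outside the support of $u$. We call the result a \emph{variant} of $u$.

Let $Y_1,\dots,Y_4$ be distinct shadows. Let $u$ be a rotation of $Y_1,Y_2,Y_4$ with $uY_1=Y_2$, and let $u'$ be a rotation of $Y_2,Y_3,Y_4$ with $u'Y_2=Y_3$. For $x,y\in Y_1$, apply in turn $u'$, $u$ and a variant of $(u'u)^{-1}$ that agrees with it on $Y_3$ and fixes $Y_2$ pointwise. This gives
\[
x\sim uy\iff x\sim u'uy\iff ux\sim u'uy\iff ux\sim y .
\]
Using $u$ and its variants, we also have $x\sim z\iff ux\sim z$ for all $z\notin Y_1\cup Y_2$. Hence swapping $x$ and $ux$ for every $x\in Y_1$ is an automorphism, and $m\leq2\sigma$.

Since $G$ is connected, some $x\in Y_1$ has a neighbour $z\notin Y_1$. If $z$ lies in no shadow of $T$, then rotations show that $z$ has a neighbour in each of them. Otherwise they show that $x$ has a neighbour in every shadow other than $Y_1$. In both cases $t\leq\Delta+1$.
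\end{proof}

Define the \emph{load} of a vertex $v$ by
\[
\mu(v)=\sum_X\frac{\log(2\tau t_X)}{\sigma_X}.
\]
Here $X$ ranges over the nodes that contain $v$ and have a free owner, $t_X$ is the degree of $X$, and $\sigma_X$ is the width of its owner. The load of a set of vertices is the sum of their loads.

\begin{lemma}\label{lem:load}
There is a constant $c_1$, depending only on $\tau$, such that every vertex satisfies
\[
\mu(v)\leq\frac2m\log\Delta+\frac{c_1}{\sqrt{\log m}} .
\]
If there is no narrow owner, then the first term can be omitted.
\end{lemma}

\begin{proof}
Let $b_X$ be the size of a child of $X$. Then $\sigma_X\geq b_X$, and $b_{X'}\geq t_Xb_X\geq2b_X$ whenever $X\subsetneq X'$. If the owner of $X$ is not narrow, then $m\leq t_X\sigma_X\leq e^{2\sqrt{\sigma_X}}$. So the term of $X$ is at most $3\sigma_X^{-1/2}=O(b_X^{-1/4}/\sqrt{\log m})$, and these terms sum to $O(1/\sqrt{\log m})$.

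Number the remaining nodes in increasing order, with parameters $t_i,\sigma_i,b_i$. By Lemma~\ref{lem:narrow}, $\sigma_i\geq\max(b_i,m/2)$ and $t_i/2\leq\Delta$. Since $\sum_i\log(4\tau)/\sigma_i=O(m^{-1/2}\log\tau)$, it remains to bound $\sum_i\log(t_i/2)/\sigma_i$.

The terms with $t_ib_i<4m$ come first. The product of their $t_i$ is less than $4m$, so they contribute at most $2\log(4m)/m$. If there are further terms, let $j$ be the first. Together they contribute at most
\[
\frac2m\log(t_j/2)+\frac{2\log\Delta}{\max(4m,t_j)} .
\]
If $t_j\leq\sqrt\Delta$, this is at most $\frac2m\log\Delta$. Otherwise $\max(4m,t_j)\geq2\sqrt m\,\Delta^{1/4}$, and the second summand is $O(m^{-1/2})$.
\end{proof}

\subsection{Automorphisms that move an atom}\label{sec:top}

Fix an integer $h\geq0$. Singletons have height $0$, and any other node has height one more than its children. Call a node \emph{small} if it has height at most $h$ and contains no node of degree greater than $\tau$. The maximal small nodes are the \emph{atoms}. They form an $A$-invariant partition of $V$. Nodes that are not small are \emph{upper} nodes. In particular, alternating nodes and the nodes $X_T$ are upper nodes, and shadows are unions of atoms.

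An atom $B$ is \emph{heavy}, with weight $w(B)=\tau$, if it has height $h$. Otherwise it is \emph{light}, with weight $w(B)=1$. The weight of a union of atoms is the sum of their weights. The parent of a light atom has degree greater than $\tau$, so every upper node has weight at least $\tau$.

\begin{proposition}\label{prop:top}
Assume that $\mu(B)\leq1/\tau$ for every light atom $B$. Let the atoms receive independent random marks, where $B$ receives any given mark with probability at most $\exp(-w(B)/2-\mu(B))$. Then there are finitely many events $E$, each determined by the marks on a non-empty set $W_E$ of atoms, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every atom $B_0$, we have $\sum_{E:\,B_0\in W_E}\Pr(E)e^{|W_E|/20}\leq1/100$.
\item If none of the events occurs, then every automorphism that preserves the marks fixes every atom setwise.
\end{enumerate}
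\end{proposition}

\begin{proof}
In this proof a node is an atom or an upper node, and we identify it with the set of atoms it contains.

\medskip\noindent\emph{The events.} Let $g\in A$ induce a permutation of prime order $p$ on the atoms. A node $Y$ is \emph{moved} if $gY\neq Y$. Call a set $W$ of moved atoms \emph{closed} if it obeys the following rules.
\begin{enumerate}[label=(R\arabic*)]
\item $gW=W$.
\item A moved node that meets $W$ is contained in $W$.
\item If $W$ contains one moved child of a thin node, then it contains all moved children of that node.
\item Let $W$ contain a moved child $Y$ of a node with owner $T$. If $T$ is free and $g$ moves the label of $Y$, then $W$ contains the shadow of that label. If $T$ is not free, then $W$ contains all moved children of $X_T$.
\end{enumerate}
The set of all moved atoms is closed, and intersections of closed sets are closed. If $W$ is a minimal non-empty closed set, we call the pair $(W,g|_W)$ a \emph{witness}. In that case $W$ is the smallest closed set containing any one of its atoms.

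For each witness, let $E$ be the event that the marks are constant on each cycle of $g|_W$, and put $W_E=W$. Property (ii) holds, because an automorphism that moves an atom has a power of prime order on the atoms. Weights and loads are $A$-invariant and all cycles have length $p$, so
\begin{equation}\label{eq:prob}
\Pr(E)\leq\exp\bigl(-w(W)/4-(1-1/p)\mu(W)\bigr).
\end{equation}

We claim that $w(W)\geq\tau^{1/4}$. This is clear if $W$ contains a heavy atom or an upper node. Otherwise take a light atom $Y\in W$. Its parent $X$ is fixed by (R2) and has degree greater than $\tau$. If $X$ is thin, then $W$ contains at least $\tau^{1/3}/c$ atoms by (R3) and Lemma~\ref{lem:thin}. If $X$ has an owner $T$, then $g$ moves the label of $Y$. If $T$ is not free, then $g$ moves a child of $X_T$ by Lemma~\ref{lem:tied}, and (R4) gives the same bound. If $T$ is free, then $W$ contains a shadow. A shadow has load at least $1$, so it contains at least $\tau$ light atoms. This proves the claim.

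\medskip\noindent\emph{Recovering a witness.} Fix $B_0$. We recover a witness with $B_0\in W$ by asking questions about $g$, each question being determined by the earlier answers. A question is skipped if its answer already follows from them. Each answer has a \emph{cost}, and for every question the sum of $e^{-\text{cost}}$ over the possible answers will be at most $1$. By induction on the number of questions,
\begin{equation}\label{eq:kraft}
\sum_{\text{witnesses with }B_0\in W}e^{-\text{total cost}}\leq1,
\end{equation}
where for each witness we use one automorphism $g$ that gives rise to it. In a yes/no question, ``no'' costs $1/\tau$ and ``yes'' costs $\log2\tau$.

First ask for $p$, at cost $2\log p$. We keep a list of atoms of $W$, initially containing only $B_0$. Take an atom on the list that has not been processed. Ask of its ancestors in turn whether they are moved, until the largest moved node $Y_0$ containing it is found. The parent of $Y_0$ is fixed. Working downwards, we find the image of each node $Y\subseteq Y_0$ from the image of its parent $X$. Let $t$ be the degree of $X$.
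\begin{enumerate}[label=(Q\arabic*)]
\item Suppose that $X$ is thin. If $X$ is moved, ask for the bijection induced by $g$ from the children of $X$ to those of $gX$, at cost $\log|P_X|$. If $X$ is fixed, ask for the non-trivial permutation induced on its children. If it moves $s$ children, the cost is $2s\log\tau$ when $t\leq\tau$, and $ct^{-1/4}s$ otherwise. These costs are admissible, since at most $t^s$ permutations move exactly $s$ points, and by Lemma~\ref{lem:thin}.
\item Suppose that $X$ has a free owner. Ask whether the label of $Y$ is moved. If it is, ask which of the $t$ labels of the owner of $gX$ is its image, at cost $\log t$.
\item Suppose that $X$ has an owner $T$ that is not free. Ask whether some child of $X_T$ is moved and, if so, whether $X_T$ is moved. If no child is moved, then $g$ fixes the labels of $T$ by Lemma~\ref{lem:tied}(i). If a child is moved but $X_T$ is fixed, ask for the permutation of its children as in (Q1). By the same lemma, this determines the images of the labels of $T$. If $X_T$ is moved, ask for the images of all labels of $T$, at cost $\log t!$.
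\end{enumerate}
In (Q2) and (Q3), $gY$ is the child of $gX$ whose label is the image of the label of $Y$. The atoms of $Y_0$ are now processed. The answers tell us which atoms (R1)--(R4) demand on account of the nodes in $Y_0$, and we add these to the list. When every atom on the list has been processed, the list is closed. So it equals $W$, and we know $g|_W$.

\medskip\noindent\emph{The total cost.} Consider first the moved labels in (Q2). Each costs at most $\log(2\tau t)$. They lie in cycles of length $p$, and once the images of $p-1$ labels of a cycle are known, both questions about the last one are skipped. By (R1) and (R4), the shadows of all labels in these cycles lie in $W$. By the definition of load, the cost is therefore at most $(1-1/p)\mu(W)$.

All other costs, apart from $2\log p$, are charged to moved nodes in $W$ as follows.
\begin{itemize}
\item An answer ``no'' is charged to the node $Y$ or $Y_0$ under consideration. Each node receives at most three of these.
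\item The answer that an upper node is moved is charged to that node.
\item The cost of a question as in (Q1) is shared equally among the moved children. Each receives at most $2\log\tau$ if $t\leq\tau$, and $O(\tau^{-1/4})$ otherwise.
\item The answer that a child of $X_T$ is moved is shared among the moved children of $X_T$. There are at least $\tau^{1/3}/c$ of them, so each receives $O(\tau^{-1/4})$.
\item For a moved node $X'$, the costs $\log t!$ of all owners $T$ with $X_T=X'$ sum to at most $2\log|P_{X'}|$ by Lemma~\ref{lem:tied}(ii). They are shared among all children of $X'$, and by Lemma~\ref{lem:thin} each receives $O(\tau^{-1/3})$.
\end{itemize}
Thus a light atom is charged $O(\tau^{-1/4})$ and any other node is charged $O(\log\tau)$. There are at most $w(W)$ light atoms in $W$. The other moved nodes in $W$ form a forest whose leaves are disjoint and have weight at least $\tau$, and whose other members have at least two children. So there are at most $2w(W)/\tau$ of them. Finally, $p\leq w(W)$ and $w(W)\geq\tau^{1/4}$. For large $\tau$, the total cost is therefore at most $(1-1/p)\mu(W)+w(W)/20$.

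Since $|W|\leq w(W)$, it follows from \eqref{eq:prob} that
\[
\Pr(E)e^{|W|/20}\leq e^{-\text{total cost}}\,e^{-3w(W)/20}\leq\tfrac1{100}e^{-\text{total cost}} .
\]
Together with \eqref{eq:kraft}, this proves (i).
\end{proof}

From now on $\tau$ is fixed.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $h=0$, so that the atoms are the vertices and all are heavy. By Lemma~\ref{lem:load}, there is an integer $k\leq C\Delta^{2/m}$ with $\log k\geq\tau/2+\mu(v)$ for all $v$. Colour the vertices independently and uniformly with $k$ colours, and use the colours as marks. By Proposition~\ref{prop:top} and Lemma~\ref{lem:LLL}, with all $\eta_i=1/20$, the colouring is distinguishing with positive probability.
\end{proof}

\subsection{Automorphisms that fix every atom}\label{sec:bottom}

Now take $h=2^\tau$. Every atom has at most $L=\tau^h$ vertices, and $L$ is an absolute constant. Let $K$ be the group of automorphisms that fix every atom setwise. For an atom $B$, let $F_B$ be the Fitting subgroup of $K^B$. It is normal in the transitive group $A^B$.

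Refine the tree of nodes inside each atom, in an $A$-invariant way, so that the stabiliser of each node acts primitively on its children. For the rest of this section, nodes and heights inside an atom refer to the refined tree. Heavy atoms have height at least $2^\tau$. Given a black-and-white colouring, the \emph{signature} of a singleton is its colour, and the signature of any other node in an atom is the multiset of signatures of its children. Colour-preserving automorphisms preserve signatures.

Using inequivalent colourings of blocks as colours for the next level is a standard device; see \cite{Gluck}, and Sabatini~\cite{Sabatini} for set stabilisers with short orbits. We need the following version.

\begin{lemma}\label{lem:signatures}
Every atom $B$ has a set $\Sigma_B$ of at least two signatures, and at least $2^\tau$ if $B$ is heavy, with the following properties. Choose a signature uniformly from $\Sigma_B$, and then a colouring $\varphi_B$ of $B$ uniformly among those with that signature. Let $S_B$ be the stabiliser of $\varphi_B$ in $F_B$.
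\begin{enumerate}[label=(\roman*)]
\item On each of its orbits, $S_B$ induces a group that is trivial or of prime order.
\item Each vertex of $B$ is fixed by $S_B$ with probability at least $1/4$.
\item If $|B|\geq3$, then for each signature in $\Sigma_B$, only the identity permutation of $B$ preserves all colourings with that signature.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a signature for a node $Y\subseteq B$. Call it \emph{tame} if, for every colouring of $Y$ with this signature, the stabiliser in $(F_B)^Y$ has property (i). Say that it is \emph{$\alpha$-rigid} if these stabilisers all fix at least $\alpha|Y|$ vertices.

By (G4), $(F_B)^Y$ induces a semiregular group on the children of $Y$. For distinct tame signatures $u,v$ of a child, let $u*v$ be the signature in which one child has signature $v$ and all others have signature $u$. The stabiliser of such a colouring fixes one child, and hence all children, so $u*v$ is tame. If $u$ is $\alpha$-rigid, then $u*v$ is $\alpha/2$-rigid, and it is $\alpha$-rigid if $v$ is too. We now proceed by height, writing $t$ for the degree of $Y$.

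At height $1$, let $a$ be the signature with exactly one black vertex. It is $1$-rigid. If $t=2$, let $b$ and $b'$ be the monochromatic signatures. If $t\geq3$, let them have two and three black vertices, respectively. Their stabilisers have order at most $3$, so they are tame.

At height $2$, the signatures $a*b$ and $a*b'$ are tame and $1/2$-rigid, and $b*b'$ is tame. If $t\geq3$, then $b'*b$ is a fourth tame signature. If $t=2$, then so is the multiset $\{a,a\}$, whose stabiliser has order at most $2$.

At height $3$, take all $u*v$ where $u$ is one of the first two of these four signatures and $v$ is any of the other three. This gives at least five tame $1/4$-rigid signatures. From $r\geq5$ such signatures, the operation $*$ produces at least $\binom r2>r$ at the next height. So there are at least $j$ of them at each height $j\geq3$.

If $B$ has height $0$, $1$ or $2$, let $\Sigma_B$ be $\{\text{black},\text{white}\}$, $\{a,b\}$ or $\{a*b,a*b'\}$, respectively. Otherwise let it be the set just constructed. Then (i) holds, and $S_B$ fixes at least a quarter of $B$ on average. The distribution of $\varphi_B$ is invariant under $A^B$, which is transitive and normalises $F_B$. This gives (ii).

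If $|B|\geq3$, then a colouring with signature in $\Sigma_B$ has a node of height $1$ that contains both colours. So for each $j\geq1$ up to the height of $B$, there are two vertices of different colours whose lowest common ancestor has height $j$. The automorphism group of the rooted tree is transitive on such pairs of leaves and preserves signatures. Hence any two vertices of $B$ receive different colours in some colouring with the given signature. This proves (iii).
\end{proof}

The next lemma controls the part of $K$ that the groups $F_B$ do not see. The group $K$ acts by conjugation on each chief factor of each $K^B$. Let $\mathcal Z$ be the set of kernels of these actions, other than $K$ itself. For $Z\in\mathcal Z$, let $I(Z)$ be the set of atoms $B$ from which $Z$ arises. Put $\kappa=\log_2L!$.

\begin{lemma}\label{lem:classes}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $B\in I(Z)$, then $K_{(B)}\leq Z$, $|K:Z|\leq2^\kappa$ and $|B|\geq3$.
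\item Each atom lies in at most $\kappa$ of the sets $I(Z)$.
\item An element of $K$ that lies in every $Z\in\mathcal Z$ induces an element of $F_B$ on every atom $B$.
\item $|I(Z)|\geq m/L$ for every $Z\in\mathcal Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $B\in I(Z)$, then $K^B$ is non-abelian and has $K/Z$ as a quotient, which gives (i). Part (ii) follows from the Jordan--H\"older theorem, and (iii) from (G3).

For (iv), let $U_1/U_2$ be a chief factor of $K$ with centraliser $Z$. Choose a normal subgroup $U$ of $K$ that is minimal subject to $U\leq U_1$ and $U\not\leq U_2$. Then $U/(U\cap U_2)$ is $K$-isomorphic to $U_1/U_2$. If $U$ acts non-trivially on an atom $B$, then $U\cap K_{(B)}\leq U\cap U_2$ by minimality. So this factor is $K$-isomorphic to a chief factor of $K^B$, and $B\in I(Z)$. Since $U\neq1$ moves at least $m$ vertices, (iv) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
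Let $C$ be large. By Lemma~\ref{lem:narrow}, it suffices to prove that $D(G)=2$ if either $m\geq C\log\Delta$, or $m\geq C$ and there is no narrow owner. In both cases $m$ is as large as we wish, and Lemma~\ref{lem:load} gives $\mu(B)\leq1/\tau$ for every atom $B$.

For each atom $B$, choose $\varphi_B$ as in Lemma~\ref{lem:signatures}, and declare $B$ to be \emph{reserved} with probability $\varepsilon=1/(20\,L!)$. All these choices are independent. We apply Lemma~\ref{lem:LLL} with $\eta=1/20$ for the colourings and $\eta=\varepsilon/20$ for the reservations. There are three families of events.

The first family is given by Proposition~\ref{prop:top}, with signatures as marks. The proposition applies because each signature has probability at most $2^{-w(B)}$. This family contributes at most $1/100$ to the sum for each colouring, and nothing to the sum for a reservation.

The second family has one event for each $Z\in\mathcal Z$, namely that fewer than $\varepsilon|I(Z)|/2$ atoms of $I(Z)$ are reserved. By Chernoff's inequality, it has probability at most $e^{-\varepsilon|I(Z)|/8}$. By Lemma~\ref{lem:classes}, this family contributes at most $\kappa e^{-\varepsilon m/(20L)}$ to each sum.

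For the third family, define the \emph{cells} to be the reserved atoms and the orbits of $S_B$ in the unreserved atoms $B$. Call $g\in K$ \emph{compatible} if, on every cell of every unreserved atom $B$, it agrees with some element of $S_B$. For a set $W$ of atoms, let $E_W$ be the event that some non-identity compatible element of inclusion-minimal support moves vertices in exactly the atoms of $W$. This event depends only on the choices made for the atoms of $W$, and it is impossible unless $|W|\geq m/L$. We claim that for every atom $B_0$ and every $s$,
\begin{equation}\label{eq:explore}
\sum_{W\ni B_0,\ |W|=s}\Pr(E_W)\leq L!\,(4/5)^{s-1}.
\end{equation}

To see this, we search for such an element $g$ by a branching procedure. Reveal the choices for $B_0$. Branch over all cells $U\subseteq B_0$ and all non-identity permutations of $U$ as candidates for $g|_U$. There are at most $L!$ branches. In general, a branch consists of a union $U$ of cells and a candidate for $g|_U$. Suppose that there are $x\in U$ and $y\notin U$ such that $y$ is adjacent to exactly one of $x$ and $gx$. Take the first such pair in a fixed order, and note that $g$ must move $y$. Reveal the choices for the atom $B$ containing $y$, if this branch has not yet done so.
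\begin{itemize}
\item If $B$ is reserved, then it has only just been revealed. Add it to $U$, and branch over its at most $L!$ permutations.
\item Otherwise let $O$ be the cell of $y$. Then $g$ must map $N(x)\cap O$ onto the different set $N(gx)\cap O$. If $O=\{y\}$, this is impossible. If not, then $S_B$ induces a regular group of prime order on $O$, and at most one of its elements does so. If there is one, add $O$ to $U$ with this permutation. If there is none, the branch dies.
\end{itemize}
The branch terminates when there is no pair $x,y$.

If $g$ is as in the definition of $E_W$ and $B_0\in W$, then some branch follows $g$ until it terminates. At that point, the permutation that agrees with $g$ on $U$ and fixes all other vertices is a non-identity compatible automorphism. By minimality it has the same support as $g$, so this branch has revealed exactly the atoms of $W$. The number of branches can increase only when a new atom is revealed. By Lemma~\ref{lem:signatures}(ii), the expected number of continuations at such a step, given everything revealed earlier on the branch, is at most $\varepsilon L!+3/4=4/5$. This proves \eqref{eq:explore}.

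The third family therefore contributes at most $\sum_{s\geq m/L}L!\,(4/5)^{s-1}e^{s/10}$ to each sum. This tends to $0$ as $m\to\infty$, since $\frac45e^{1/10}<1$. So Lemma~\ref{lem:LLL} applies, and we fix an outcome in which none of the events occurs.

It remains to recolour some reserved atoms. Let $\mathcal R$ be the set of reserved atoms with at least three vertices. Let $H$ be the group of elements of $K$ that preserve $\varphi_B$ for every unreserved atom $B$. An element of $H$ that lies in every $Z\in\mathcal Z$ is compatible by Lemma~\ref{lem:classes}(iii), and so is the identity.

Let $\mathcal S$ be a set of atoms, and let $n$ be the number of $Z\in\mathcal Z$ with $I(Z)\subseteq\mathcal S$. By Lemma~\ref{lem:classes}(i), the group $H[\mathcal S]$ of Lemma~\ref{lem:hall} lies in all the other members of $\mathcal Z$. It therefore embeds in a product of $n$ groups $K/Z$, and $|H[\mathcal S]|\leq2^{\kappa n}$. Each $I(Z)$ contains at least $\varepsilon m/(2L)\geq\kappa^2$ members of $\mathcal R$, and each atom lies in at most $\kappa$ of these sets. Double counting gives $\kappa^2n\leq\kappa|\mathcal S\cap\mathcal R|$. Hence $|H[\mathcal S]|\leq2^{|\mathcal S\cap\mathcal R|}$.

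By Lemmas~\ref{lem:hall} and~\ref{lem:signatures}(iii), we can recolour the atoms of $\mathcal R$, without changing their signatures, so that no non-identity element of $H$ preserves the result. An automorphism preserving the final $2$-colouring preserves signatures, so it lies in $K$ by Proposition~\ref{prop:top}. It then lies in $H$, and so it is the identity.
\end{proof}

\section{The proof of Theorem~\ref{thm:gaps}}

Let $G$ be connected and vertex-transitive of valency $\Delta\geq2$. We may assume that $G$ is not complete, since $D(K_{\Delta+1})=\Delta+1$ is consistent with both statements.

\subsection{Graphs with twins}

Suppose that $G$ has twin classes of size $t\geq2$. The quotient $Q$ by these classes is connected and vertex-transitive, of valency $r$ say. Either $G=Q[tK_1]$ and $\Delta=tr$, or $G=Q[K_t]$ and $\Delta+1=t(r+1)$. In the second case $r\geq2$, because $G$ is not complete. The group $A$ is the wreath product of the symmetric group of degree $t$ with $\Aut Q$. Together with Lemma~\ref{lem:degree}, this gives
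\begin{equation}\label{eq:twins}
D(G)=\min\Bigl\{k:\binom kt\geq D(Q)\Bigr\},\qquad 2\leq D(Q)\leq r+1\leq\frac\Delta t+1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}(2)]
An automorphism that moves only two or three vertices yields twins. So if $G$ has no twins, then $m\geq4$, and $D(G)\leq C\sqrt\Delta$ by Theorem~\ref{thm:main}(1). If $G$ has twins and $t<\sqrt\Delta$, then \eqref{eq:twins} gives $D(G)\leq t+\lceil\sqrt{2\Delta}\rceil\leq4\sqrt\Delta$. If $t\geq\sqrt\Delta$, it gives $D(G)=t+1$, and $t=D(G)-1$ satisfies one of the two divisibility conditions. So the condition is necessary with $C'=\max(C,4)$.

Conversely, let $t=d-1\geq\sqrt\Delta$. If $\Delta=tr$, take $K_{r+1}[tK_1]$. If $\Delta+1=t(r+1)$ with $r\geq2$, take $K_{r,r}[K_t]$. By \eqref{eq:twins}, these graphs have distinguishing number $d$.
\end{proof}

Now let $\Delta\geq5$ and $G\neq K_{\Delta,\Delta}$. As $D(K_{\Delta,\Delta})=\Delta+1$, part (1) will follow once we show that $D(G)\leq\Delta-1$. If $G$ has twins, then $t\leq\Delta/2$, so $\binom{\Delta-1}t\geq\Delta-1\geq D(Q)$ and we are done by \eqref{eq:twins}.

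\subsection{Graphs without twins}

The remaining argument is elementary. Cases 1 and 3 below adapt ideas from \cite[Lemmas 3.2 and 3.10]{LV}. An \emph{$s$-arc} is a non-backtracking walk of length $s$.

\begin{proof}[Proof of Theorem~\ref{thm:gaps}(1)]
Assume that $G$ has no twins. We use the colours $1,\dots,\Delta-2$ and black.

\medskip\noindent\emph{Case 1: the orbits of $A_v$ on $N(v)$ have sizes $1$ and $\Delta-1$.} Joining each vertex to the neighbour fixed by its stabiliser gives an $A$-invariant perfect matching. Remove it, and let $H_1,\dots,H_n$ be the components, which have valency $\Delta-1$.

Suppose that $n=1$. Then $H_1\neq K_\Delta$, since $G$ has more than $\Delta$ vertices. Also $H_1\neq K_{\Delta-1,\Delta-1}$, since the matching edges would then join twins. So $D(G)\leq D(H_1)\leq\Delta-1$ by Lemma~\ref{lem:degree}.

Suppose that $n\geq2$. Then every matching edge joins two different components. Contracting the components gives a connected vertex-transitive graph, which has no cut vertex. So we may number them so that some $v_1\in H_1$ is matched to a vertex $v_2\in H_2$, and each $H_i$ with $i\geq3$ has a vertex $v_i$ matched into $H_2\cup\dots\cup H_{i-1}$.

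Colour $v_1$ black, and give the rest of $H_1$ colour $1$. For $i\geq2$, colour $H_i$ by breadth-first search from $v_i$, giving distinct colours to the uncoloured neighbours of each vertex in turn. This uses all $\Delta-1$ colours, and no non-identity automorphism of $H_i$ fixes $v_i$ and preserves the colouring. A colour-preserving automorphism of $G$ fixes $H_1$ setwise, and hence fixes $v_1$. It then fixes $H_2,\dots,H_n$ pointwise in turn, and finally fixes $H_1$ pointwise because of the matching.

\medskip
In the other two cases we use the following \emph{greedy extension}. Let $F$ be a connected set of coloured vertices. Choose $x\in F$ and an orbit of $A_{(F)}$ on $N(x)\setminus F$, give its vertices distinct non-black colours, add them to $F$, and repeat. If all these orbits have size at most $\Delta-2$, we obtain a colouring that is not preserved by any non-identity automorphism fixing the original $F$ pointwise.

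\medskip\noindent\emph{Case 2: Case 1 does not hold, and $A$ is not transitive on $2$-arcs.} For every edge $uv$, the group $A_u\cap A_v$ is intransitive on $N(u)\setminus\{v\}$. So the greedy extension works whenever $|F|\geq2$.

If $G$ has no triangles, colour an edge $uv$ black. Colour each orbit of $A_u\cap A_v$ on $N(u)\setminus\{v\}$ and on $N(v)\setminus\{u\}$ with distinct non-black colours. Some orbit in $N(u)\setminus\{v\}$ has size less than $\Delta-2$, so we can arrange that $u$ and $v$ see different multisets of colours. Then $u$, $v$ and all their neighbours are fixed by any colour-preserving automorphism, and we extend greedily.

Now suppose that $G$ has triangles. We claim that the graph induced on $N(u)$ is not complete multipartite. Otherwise, as $G$ is not complete, there are non-adjacent $x,v\in N(u)$ with a common neighbour $u'\in N(u)$. All neighbourhoods induce complete multipartite graphs, so any $y\in N(x)\setminus\{u,u'\}$ is adjacent to $u$ or $u'$. Within the neighbourhood of that vertex, $x$ and $v$ have the same neighbours, so $y\sim v$. This makes $x$ and $v$ twins, which proves the claim.

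So there are non-adjacent $x,v\in N(u)$ and a vertex of $N(u)$ adjacent to exactly one of them. Colour $x,u,v$ black, give the other neighbours of $u$ distinct non-black colours, and extend greedily. A colour-preserving automorphism fixes $u$, then its non-black neighbours, and then $x$ and $v$. So it is the identity.

\medskip\noindent\emph{Case 3: $A$ is transitive on $2$-arcs.} As $G$ is not complete, it has girth $\gamma\geq4$. The greedy extension works whenever $F$ contains a cycle. Indeed, suppose that $A_{(F)}$ has an orbit of size $\Delta-1$ on $N(x)\setminus F$. For every $s\geq1$, there is an $s$-arc in $F$ that ends at $x$, and its stabiliser is transitive on its $\Delta-1$ extensions. By induction, $A$ is transitive on $s$-arcs for all $s$. This is impossible in a finite graph of valency at least $3$.

Let $v_0\dots v_{\gamma-1}$ be a shortest cycle. Choose a neighbour $u$ of $v_0$ that is not on the cycle and not adjacent to $v_{\gamma-2}$. For $\gamma=4$, it exists because $v_0$ and $v_2$ are not twins. Colour the induced path $u,v_0,\dots,v_{\gamma-2}$ black, and give the other $\Delta-2$ neighbours of $v_0$ distinct non-black colours. The coloured vertices include the cycle. After a greedy extension, it only remains to prevent the reversal of the black path.

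Suppose that $v_0$ has a non-black neighbour $z$ that is not adjacent to $v_{\gamma-2}$. Exchanging the colours of $z$ and $v_{\gamma-1}$ changes the multiset of colours on $N(v_{\gamma-2})$, but not that on $N(u)$. So one of these two colourings is distinguishing.

If there is no such $z$, then $\gamma=4$, and $v_0$ and $v_2$ have exactly $\Delta-1$ common neighbours. By transitivity on $2$-arcs, every vertex at distance $2$ from $v_0$ is adjacent to all but one vertex of $N(v_0)$. Counting edges shows that there are $\Delta$ such vertices, and that each misses a different vertex of $N(v_0)$. They are therefore fixed whenever $v_0$ and its neighbours are. So before extending greedily, we may give all non-black neighbours of $v_1$ colour $1$. Then $v_0$ and $v_1$ cannot be interchanged, and the colouring is distinguishing.
\end{proof}

\end{document}
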